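\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathcal G}
\newcommand{\kb}{\bar k}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\dv}{div}

\title{A stably irrational variety with rational reduction\\
at almost every prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Frei, Hassett and V\'arilly-Alvarado \cite[\S1]{FHV} ask whether a variety
over a number field which is not geometrically rational can have rational
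reduction at infinitely many places, or at a set of places of positive
density. We show that this can happen at all but finitely many places.
\emph{There is a smooth projective sixfold over $\Q$ which is not stably
rational over $\C$, and whose reduction modulo $p$ is rational over $\F_p$
for every sufficiently large $p$} (Corollary~\ref{overQ}).

Over $\F_p(t)$, with $p$ odd, the construction gives a family over
$\bar\F_p$ whose closed fibres are all rational, while the geometric generic
fibre is not stably rational (Corollary~\ref{overFp}). So the birational
isotriviality theorem of Bogomolov, B\"ohning and Graf von Bothmer does not
extend to all algebraically closed fields. This answers the first part of
\cite[Question~4.2]{BBB}. We do not settle the second part, which concerns
$\bar\Q$.

The closest earlier result is in \cite{FHV}. There a Brauer class on a
sufficiently general K3 surface is shown to vanish at a set of places of
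positive density, and this yields cubic fourfolds, conjectured in that paper
to be irrational, with rational reduction at such a set. Maulik and Tayou
\cite{MT} obtain infinitely many places of vanishing under other hypotheses.
Varieties that are irrational over $\Q$ and rational modulo almost every
prime are known (see \cite{FJ} and its references), but those are rational
over $\C$.

As in \cite{HPT} and \cite{FHV}, rationality will be controlled by a Brauer
class on a surface. In \S\ref{criterion} we attach a sixfold to such a class,
and use the method of Colliot-Th\'el\`ene and Ojanguren \cite{CTO} to detect
its irrationality. In \S\ref{class} we construct a geometrically nonzero class
that vanishes at almost every place.

\section{A criterion for rationality}\label{criterion}

All fields have characteristic different from $2$. We write $H^i(F)$ for
Galois cohomology with coefficients $\Z/2$, and $(a_1,\dots,a_i)$ for the cup
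product of the classes of $a_1,\dots,a_i\in F^\times$. Thus $(a,b)=0$ if and
only if $b$ is a norm from $F(\sqrt a)$. A discrete valuation
$w:F^\times\twoheadrightarrow\Z$ has a residue map $\partial_w$, which
factors through the completion. If $a,b$ are units then
$\partial_w(a,b,c)=w(c)\,(\bar a,\bar b)$.

Put
$$N_{a,b}(z)=z_0^2-az_1^2-bz_2^2+abz_3^2 .$$
We use three known results.

\begin{theorem}\label{known}
Let $F$ be a field and $a,b,c\in F^\times$.
\begin{enumerate}
\item {\rm (Knebusch's norm principle; see \cite[VII \S5]{Lam})}
The nonzero values of $N_{a,b}$ over $F$ form a group $D(F)$, which is all of
$F^\times$ if $(a,b)=0$. For a finite extension $F'/F$, the norm maps $D(F')$
into $D(F)$.
\item {\rm (Arason \cite[Satz 5.6]{Ara})}
If $M$ is the function field of the quadric $N_{a,b}(z)=c$ over $F$, then the
kernel of $H^3(F)\to H^3(M)$ is generated by $(a,b,c)$. In particular
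$(a,b,c)=0$ if $c\in D(F)$.
\item {\rm (\cite[\S1]{CTO})}
Suppose $F$ is stably rational over an algebraically closed field $k$. A class
in $H^3(F)$ is zero if its residue vanishes at every discrete valuation of $F$
that is trivial on $k$.
\end{enumerate}
\end{theorem}

The equation in the next lemma is modelled on that of a Ch\^atelet surface.

\begin{lemma}\label{crit}
Let $k$ be a field and $K=k(s,x)$ a rational function field. Let $L=K(\theta)$
be an extension of degree $n>1$, where $n$ is a power of $2$, and let $g$ be
the minimal polynomial of $\theta$. Let $M$ be the function field of the
quadric
$$N_{s,x}(z)=g(u)\,g(u+1)$$
over $K(u)$. It has transcendence degree $6$ over $k$.
\begin{enumerate}
\item If $(s,x)=0$ in $H^2(L)$, then $M$ is rational over $k$.
\item Suppose $k$ is algebraically closed, and $s,x$ have even value at every
discrete valuation of $L$ trivial on $k$. If $(s,x)\neq0$ in $H^2(L)$, then
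$M$ is not stably rational over $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The polynomials $g(u)$ and $g(u+1)$ are the norms of $u-\theta$ and
$u+1-\theta$ from $L(u)$ to $K(u)$. By Theorem~\ref{known}(1) their product is
a value of $N_{s,x}$ over $K(u)$. The quadric is smooth and has a point, so it
is rational over $K(u)$.

(2) The classes $\alpha=(s,x,g(u))$ and $\beta=(s,x,g(u+1))$ are nonzero in
$H^3(K(u))$, since each has a residue equal to $(s,x)\in H^2(L)$. By
Theorem~\ref{known}(2), the kernel of $H^3(K(u))\to H^3(M)$ is generated by
$\alpha+\beta$. So in $H^3(M)$ we have $\alpha=\beta\neq0$. By
Theorem~\ref{known}(3) it suffices to show that $\partial_w\alpha=0$ for each
discrete valuation $w$ of $M$ trivial on $k$.

Suppose first that $w$ is trivial on $K$. Then $s,x$ are units, and we need
only see that one of $g(u)$, $g(u+1)$ has even value. If $w(u)<0$, both have
value $nw(u)$. If $w(u)\geq0$, one of them is a unit, because they are coprime
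in $K[u]$. Indeed they are monic and irreducible, and their coefficients of
$u^{n-1}$ differ by $n\neq0$.

Now suppose that $w$ is nontrivial on $K$. Observe that $(s,x)$ vanishes in
the completion of $L$ at any discrete valuation trivial on $k$. For $s$ and
$x$ are units there, up to squares. The residue field has transcendence degree
at most $1$ over $k$, so the reduced conic has a point by Tsen's theorem, and
this point lifts by Hensel's lemma.

Let $\Omega$ be the completion of $M$ at $w$, and write
$L\otimes_K\Omega$ as a product of fields $\Omega_j$. Each $\Omega_j$ is
complete for a discrete valuation that is nontrivial on $L$, so it contains a
completion of $L$. Hence $(s,x)=0$ in $H^2(\Omega_j)$. By
Theorem~\ref{known}(1),
$$g(u)=\prod_j N_{\Omega_j/\Omega}(u-\theta)$$
is a value of $N_{s,x}$ over $\Omega$. So $\alpha=0$ in $H^3(\Omega)$, and
$\partial_w\alpha=0$.
\end{proof}

\section{A class that vanishes at almost every place}\label{class}

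We look for the class on a product $C\times E$, where $E$ is an elliptic curve
without complex multiplication. Every good reduction of $E$ has extra
endomorphisms, and these kill some Brauer classes. The trouble is that the
classes killed depend on the place. We will list fifteen classes of which at
least one is always killed. Then we construct $C$ so that all fifteen pull
back to the same class on $C\times E$, and check that this class is
geometrically nonzero.

By a \emph{marked curve} $(B,T)$ over a field $\kappa$ we mean an elliptic
curve with a $\kappa$-rational point of order $2$. It has an equation
$y^2=x\,q(x)$, with $q$ monic quadratic and $T=(0,0)$. We write $x_T$ for the
coordinate $x$. This function has divisor $2(T)-2(O)$, and is a square in the
completion of $\kappa(B)$ at $O$. The equation also shows that it has even
value at any discrete valuation, trivial on $\kappa$, of any field containing
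$\kappa(B)$.

We identify an elliptic curve with its $\Pic^0$. For a smooth projective curve
$C$ over an algebraically closed field $\kappa$, we embed $\Pic^0(C)[2]$ in
$\kappa(C)^\times/\kappa(C)^{\times2}$ by sending $[\Delta]$ to a function
with divisor $2\Delta$. We say that the function \emph{represents} the point.

Fix a marked curve $(E,P)$, with equation $y^2=x(x^2+ax+b)$. Let
$\pi:E\to E'$ be the quotient by $\gen P$. Then $E'$ has equation
$$Y^2=X\big((X-a)^2-4b\big),\qquad \pi^*X=(y/x)^2,$$
and $\pi(E[2])$ is generated by $P'=(0,0)$. The first two lemmas are explicit
cases of the known description of Brauer classes on a product in terms of
homomorphisms (see \cite{SZ}).

\begin{lemma}\label{kill}
Let $(B,T)$ be a marked curve over $\kappa$. Suppose there is a
$\kappa$-isogeny $\psi:E\to B$ with $\psi(P)=0$ and $\psi(E[2])=\gen T$. Then
$(x_T,x)=0$ in $H^2(\kappa(B\times E))$.
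\end{lemma}

\begin{proof}
On $E'\times E$ we have the identity
$$4x\big((y/x)^2-X\big)=4(x^2+ax+b-xX)=(2x+a-X)^2-X(Y/X)^2 .$$
So $x$ is a norm from the extension generated by $\sqrt X$, and $(X,x)=0$.

Write $\psi=\rho\pi$, so that $\rho(P')=T$. The dual isogeny
$\hat\rho:B\to E'$ pulls the class of $(P')-(O)$ back to that of $(T)-(O)$.
Hence $X\circ\hat\rho=c\,x_Tf^2$ with $c\in\kappa^\times$ and
$f\in\kappa(B)$. Both $X\circ\hat\rho$ and $x_T$ are squares in the completion
at $O$, so $c$ is a square in $\kappa$. Now pull back $(X,x)=0$ along
$\hat\rho\times1$.
\end{proof}

\begin{lemma}\label{converse}
Let $\kappa$ be algebraically closed, and let $C$ be a smooth projective curve
over $\kappa$. Let $s\in\kappa(C)$ represent a point $\chi\in\Pic^0(C)$ of
order $2$. If $(s,x)=0$ in $H^2(\kappa(C\times E))$, then there is a
homomorphism $\phi:E\to\Pic^0(C)$ with $\phi(P)=0$ and
$\phi(E[2])=\gen\chi$.
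\end{lemma}

\begin{proof}
Let $F=\kappa(C)$ and $F'=F(\sqrt s)$, and let $\sigma$ be the involution of
$F'/F$. By assumption $x=f\cdot\sigma f$ for some $f\in F'(E)$. The divisor
$\Delta=\dv f-(P)+(O)$ on $E_{F'}$ satisfies $\Delta+\sigma\Delta=0$. Since
$\sigma$ permutes the prime divisors, $\Delta=\Delta_1-\sigma\Delta_1$ for
some divisor $\Delta_1$. Let $z\in E(F')$ be the sum of $\Delta_1$ in the
group law. Then $z-\sigma z=P$.

Thus $h=\pi(z)$ lies in $E'(F)$, while $z\notin E(F)$. So $h$ is a nonconstant
map $C\to E'$, and $F'=F(z)=F(\sqrt{X\circ h})$. It follows that
$X\circ h\equiv s$ modulo squares, that is, $h^*P'=\chi$. Take
$\phi=h^*\circ\pi$.
\end{proof}

Assume from now on that all of $E[2]$ is rational, and fix a second point
$R\neq P$ of order $2$. Let $\G$ be the set of cyclic subgroups of $E[16]$
that contain $R$. It has $1+2+4+8=15$ elements, permuted by the Galois group.
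For $G\in\G$ let $\nu_G:E\to E_G$ be the quotient by $G$, and put
$T_G=\nu_G(P)$. Then $\nu_G(R)=0$, and $(E_G,T_G)$ is a marked curve over the
field of definition of $G$.

\begin{lemma}\label{fifteen}
Suppose $\End_\kappa(E)\neq\Z$. Then there are $G\in\G$ defined over $\kappa$
and a $\kappa$-isogeny $\psi:E\to E_G$ with $\psi(P)=0$ and $\psi(R)=T_G$.
\end{lemma}

\begin{proof}
It suffices to obtain $\psi(R)=T_G$ and $\psi(P)\in\gen{T_G}$, since we may
add $\nu_G$ to $\psi$. The ring $\End_\kappa(E)/2$ embeds in $\End(E[2])$, so
some $f\in\End_\kappa(E)$ does not act as a scalar on $E[2]$. If
$f(R)\notin\gen R$, take $G=\gen R$ and $\psi=\nu_Gf$.

Otherwise, adding $1$ to $f$ if necessary, we have $f(R)=0$ and
$f(P)\neq0$. Since
$$\deg(f+2)+\deg(f-2)-2\deg f=8,$$
we may also assume, adding $\pm2$ if necessary, that $16\nmid\deg f$. Choose a
point $W$ of order $2$ different from $R$ and from $f(P)$, and let $\omega$ be
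the quotient map by $\gen W$. Let $G$ be the $2$-primary part of
$\ker(\omega f)$. It is defined over $\kappa$, its order is at most $16$, and
$G\cap E[2]=\gen R$. So $G\in\G$.

We have $\omega f=\tau\nu_G$, where $\tau$ has odd degree. Neither $f(P)$ nor
$R$ lies in $\gen W$, so $\tau(T_G)=\omega f(P)=\omega(R)$. Put
$\psi=\hat\tau\omega$. Then $\psi(R)=(\deg\tau)T_G=T_G$ and $\psi(W)=0$. As
$R$ and $W$ generate $E[2]$, this is what we needed.
\end{proof}

Now let $k$ be a global field, with separable closure $k^s\subseteq\kb$. Take
$E,P,R$ over $k$, and assume $\End_{\kb}(E)=\Z$. Choose equations
$y^2=x\,q_G(x)$ for the marked curves $(E_G,T_G)$ compatibly with the Galois
action: for one $G$ in each orbit choose an equation over the field of
definition of $G$, and conjugate it. The \emph{roots} will mean the thirty
roots of the $q_G$. They are nonzero.

\begin{lemma}\label{choice}
The equations can be chosen so that:
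\begin{enumerate}
\item The thirty roots are distinct.
\item For any roots $r$ of $q_G$ and $r'$ of $q_{G'}$ with $G\neq G'$, there
is a valuation $v:\kb^\times\twoheadrightarrow\Q$ of odd residue
characteristic with the following properties. The curve $E$ has good
reduction at $v$, all roots are units, $r\equiv r'$, and no third root is
congruent to $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start from any compatible choice. Let $k'/k$ be a finite Galois extension over
which every $G$ is defined, and which contains the square roots of all the
roots. The Galois-equivariant families $(c_G)_{G\in\G}$ in $k^s$ form a
$k$-vector space $V$ of dimension $15$. If all $c_G$ are nonzero, we may
replace $q_G(x)$ by $c_G^4\,q_G(x/c_G^2)$. This gives another equation for the
same marked curve, and multiplies its roots by $c_G^2$.

To each pair $(G,r),(G',r')$ assign a different finite place $v$ of $k$ that
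splits completely in $k'$, and extend it to $\kb$. There are infinitely many
such places. So we may assume that the residue field has odd order at least
$7$, that $E$ has good reduction, and that the two roots of each $q_H$ are
incongruent units. The extension of $v$ identifies $V\otimes k_v$ with
$k_v^{\G}$.

At this place require that all $c_H$ be units, that $c_G\equiv1$, and that
$c_{G'}\equiv\sqrt{r/r'}$. For each $H\neq G,G'$, require that
$c_H^2\rho\not\equiv r$ for both roots $\rho$ of $q_H$; this excludes at most
four nonzero residues. These conditions define a nonempty open subset of
$V\otimes k_v$. It remains nonempty and open after we remove the hypersurface
on which two of the rescaled roots coincide. Weak approximation gives an
element of $V$ lying in all these sets.
\end{proof}

Fix such equations. Let $C$ be the curve with function field generated over
$k^s(s)$ by elements $y_G$ with
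$$y_G^2=s\,q_G(s)\qquad(G\in\G).$$
It is defined over $k$, a Galois automorphism $\gamma$ sending $y_G$ to
$y_{\gamma G}$. We take its smooth projective model. By Lemma~\ref{choice}(1),
$\kb(C)/\kb(s)$ is Galois with group $(\Z/2)^{\G}$.

The map $h_G=(s,y_G):C\to E_G$ has degree $2^{14}$, and is defined over the
field of definition of $G$. It pulls $x_{T_G}$ back to $s$. So $s$ represents
the point $\chi=h_G^*T_G$ of $J=\Pic^0(C_{\kb})$, which is the same for all
$G$. Let $A\subseteq J$ be the image of
$$\mu=\sum_G h_G^*:\ \prod_{G\in\G}E_G\longrightarrow J .$$
The next two lemmas take place over $\kb$.

\begin{lemma}\label{noextra}
Every homomorphism $E\to J$ has image in $A$.
\end{lemma}

\begin{proof}
For nonempty $I\subseteq\G$ put $f_I=\prod_{G\in I}s\,q_G(s)$. Let $C_I$ be
the smooth projective curve with function field $\kb(s,\sqrt{f_I})$, and let
$J_I$ be its Jacobian. Decomposing by the characters of $(\Z/2)^\G$, we see
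that pullback gives an isogeny $\prod_IJ_I\to J$. The factors with $|I|=1$
have image $A$. So suppose that $|I|\geq2$, and that $J_I$ contains an
elliptic curve $B$ isogenous to $E$. Dualizing the inclusion gives a map
$h:C_I\to B$ such that $h^*$ is the inclusion.

Let $Z$ be the set of roots of the $q_G$ with $G\in I$. Take a point of
$B[2]$. Like any $2$-torsion point of a hyperelliptic Jacobian, it is
represented by a function
$$f=\prod_{\rho\in\Sigma}(s-\rho),\qquad \Sigma\subseteq Z\cup\{0\}.$$
We claim that $\Sigma$ contains $Z$ or is disjoint from it. Granting this, $f$
is congruent to $1$ or $s$ modulo squares in $\kb(C_I)$. Then $B[2]$ has at
most two elements, which is absurd.

Let $r,r'\in Z$ be roots of different $q_G$, and let $v$ be as in
Lemma~\ref{choice}(2). Choose an irrational number $\epsilon$ with
$0<\epsilon<v(r-r')$, and extend $v$ to $\kb(s)$ by
$$w\Big(\sum_i a_i(s-r)^i\Big)=\min_i\big(v(a_i)+i\epsilon\big).$$
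The value group is $\Lambda=\Q\oplus\Z\epsilon$. We have
$w(s-r)=w(s-r')=\epsilon$, and $w(s-\rho)=0$ for the other
$\rho\in Z\cup\{0\}$. Thus $f_I/(s-r)^2$ is a unit. As the residue
characteristic is odd, $w$ extends to $\kb(C_I)$ with the same value group.

Being isogenous to $E$, the curve $B$ has good reduction at $v$. So it has an
equation $\eta^2=(\xi-e_1)(\xi-e_2)(\xi-e_3)$ with $v$-integral $e_i$ whose
differences are units. View $\xi$ as a function on $C_I$ through $h$. Either
the three values $w(\xi-e_i)$ are equal, or two of them are zero. Their sum is
in $2\Lambda$, so each of them is. The functions $\xi-e_i$ represent the
nonzero points of $B[2]$, and so $w(f)\in2\Lambda$. Hence $\Sigma$ contains
both or neither of $r,r'$. Since $|I|\geq2$, such pairs connect all of $Z$,
and the claim follows.
\end{proof}

\begin{lemma}\label{nonzero}
The class $(s,x)$ is nonzero in $H^2(\kb(C\times E))$.
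\end{lemma}

\begin{proof}
We first find the kernel of $\mu$. The map $h_{G*}h_{G'}^*$ is $2^{14}$ if
$G=G'$ and is $0$ otherwise, so the kernel is a finite \'etale $2$-group.
Choose one root $r_G$ of each $q_G$. The image of $E_G[2]$ is generated by the
points represented by $s$ and $s-r_G$. By Kummer theory, the kernel of
$$\kb(s)^\times/\kb(s)^{\times2}\longrightarrow
\kb(C)^\times/\kb(C)^{\times2}$$
is generated by the $s\,q_G(s)$. Hence $s$ and the fifteen functions $s-r_G$
are independent modulo squares in $\kb(C)$. So $\chi\neq0$, each $h_G^*$ is
injective, and the $2$-torsion of $\ker\mu$ consists of the points
$(m_GT_G)_G$ with $\sum m_G$ even.

Let $\sigma_G$ be the automorphism of $C$ that changes the sign of $y_G$ only.
It acts by $-1$ on $h_G^*E_G$, and trivially on $h_{G'}^*E_{G'}$ for
$G'\neq G$. If $\mu((z_G)_G)=0$, then applying $1-\sigma_G^*$ gives
$h_G^*(2z_G)=0$, so $2z_G=0$. Thus $\ker\mu$ is killed by $2$, and
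$$\mu^{-1}\gen\chi=\prod_G\gen{T_G}.$$
Let $\lambda$ be the quotient map $A\to A/\gen\chi$. Then $\lambda\mu$ is
identified with the product of the $2$-isogenies $E_G\to E_G/\gen{T_G}$. Let
$\delta$ be the product of their duals, so that $\lambda\mu\delta=2$.

Suppose $(s,x)=0$. Lemmas~\ref{converse} and~\ref{noextra} give $\phi:E\to A$
with $\phi(P)=0$ and $\phi(R)=\chi$. Since $\lambda\phi$ kills $E[2]$, we can
write $\lambda\phi=2\phi_1=\lambda\mu\delta\phi_1$. As $\lambda$ is an
isogeny, $\phi=\mu\delta\phi_1$. Now $\Hom(E,E_G)=\Z\nu_G$, because
$\End(E)=\Z$ and $G$ is cyclic. So every homomorphism $E\to\prod E_G$ kills
$R$. Applying this to $\delta\phi_1$ gives $\phi(R)=0$, a contradiction.
\end{proof}

For a finite place $v$ of $k$ let $\kappa_v$ be the residue field. We indicate
reduction by a subscript $v$. \emph{Almost all} means all but finitely many.

\begin{lemma}\label{zero}
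For almost all $v$, we have $(s,x)=0$ in $H^2(\kappa_v(C_v\times E_v))$.
\end{lemma}

\begin{proof}
Discard the places of residue characteristic $2$, those where the equation of
$E$ has bad reduction, those ramified in the field $k'$ used in
Lemma~\ref{choice}, and those above which the roots are not pairwise
incongruent units. Let $v$ be one of the others, and extend it to $\kb$.
Reduction identifies $\G$ with the corresponding set for $E_v$, compatibly
with the action of the decomposition group. The equations of the $(E_G,T_G)$
reduce to Galois-compatible equations for the quotients of $E_v$, with thirty
distinct roots. So $C_v$ is the curve obtained from these equations by the
construction above.

An elliptic curve over a finite field has endomorphisms other than integers
defined over that field \cite{Tate}. By Lemmas~\ref{fifteen} and~\ref{kill}
there is $G\in\G$, defined over $\kappa_v$, such that $(x_{T_G},x)=0$ in the
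function field of $(E_v)_G\times E_v$ over $\kappa_v$. The map
$h_G:C_v\to(E_v)_G$ is defined over $\kappa_v$, and pulls $x_{T_G}$ back
to~$s$.
\end{proof}

We can now write down the variety. The polynomial
$$g(u)=\prod\Big(u\pm y+\sum_{G\in\G}\pm y_G\Big),$$
where the product is over all $2^{16}$ choices of sign, lies in $k[s,x,u]$.
Let $\mathcal Y\subset\mathbb A^7_k$ be the hypersurface
$$z_0^2-sz_1^2-xz_2^2+sxz_3^2=g(u)\,g(u+1).$$
It is geometrically integral. It is also unirational over $k$, since the
quadric acquires a point over $k(\sqrt s,x,u)$.

\begin{theorem}\label{main}
The sixfold $\mathcal Y$ is not stably rational over $\kb$. For almost all
$v$, its reduction $\mathcal Y_v$ is rational over $\kappa_v$.
\end{theorem}

\begin{proof}
The extension $\kb(C\times E)/\kb(s,x)$ is Galois, with group the $2^{16}$
sign changes of $y$ and the $y_G$. These sixteen elements are linearly
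independent over $\kb(s,x)$, as they belong to distinct characters. So
$\theta=y+\sum y_G$ has trivial stabilizer. It is therefore a primitive
element, with minimal polynomial $g$. The functions $s$ and $x$ are pulled
back from the coordinates of marked curves, so they have even value at every
discrete valuation trivial on $\kb$. Lemmas~\ref{nonzero} and~\ref{crit}(2)
give the first statement.

For $v$ as in Lemma~\ref{zero}, the same argument shows that $\theta$
generates $\kappa_v(C_v\times E_v)$ over $\kappa_v(s,x)$, with minimal
polynomial the reduction of $g$. Lemmas~\ref{zero} and~\ref{crit}(1) give the
second statement.
\end{proof}

\begin{cor}\label{overQ}
For each $d\geq6$ there is a smooth projective unirational variety of
dimension $d$ over $\Q$ which is not stably rational over $\C$, and whose
reduction modulo $p$ is smooth and rational over $\F_p$ for almost all $p$.
\end{cor}

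\begin{proof}
Take $k=\Q$ and $E:y^2=x(x-1)(x-3)$. Its $j$-invariant $21952/9$ is not an
integer, so $E$ has no complex multiplication. Let $\mathcal X$ be a smooth
projective model of $\mathcal Y\times\mathbb P^{d-6}$. The birational
equivalence spreads out over $\Z[1/N]$ for some $N$, so almost every reduction
of $\mathcal X$ is smooth and rational. If $\mathcal X$ were stably rational
over $\C$, then specializing the coefficients of a birational map would make
it stably rational over $\bar\Q$, contrary to Theorem~\ref{main}.
\end{proof}

\begin{cor}\label{overFp}
Let $p$ be an odd prime. There is a flat projective family of integral
sixfolds over a nonempty open subset of $\mathbb A^1_{\bar\F_p}$, all of whose
closed fibres are rational, and whose geometric generic fibre is not stably
rational. In particular the family is not birationally isotrivial.
\end{cor}

\begin{proof}
Take $k=\F_p(t)$ and $E:y^2=x(x-1)(x-t)$. Its $j$-invariant is transcendental
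over $\F_p$, so $\End_{\kb}(E)=\Z$. The closure of $\mathcal Y$ in
$\mathbb P^7_k$ spreads out to a flat family with geometrically integral
fibres over an open subset of the $t$-line. Remove the finitely many places
excluded in Theorem~\ref{main}, and extend scalars to $\bar\F_p$.
\end{proof}

\begin{question}
By Castelnuovo's criterion and semicontinuity, a smooth projective surface
over $\Q$ with a smooth rational reduction is rational over $\C$. The examples
above start in dimension $6$. What is the least dimension of a geometrically
irrational variety over $\Q$ with rational reduction at almost every prime?
\end{question}

\begin{thebibliography}{99}

\bibitem{Ara} J.~Kr. Arason, Cohomologische Invarianten quadratischer Formen,
\emph{J. Algebra} 36 (1975), 448--491.

\bibitem{BBB} F. Bogomolov, C. B\"ohning and H.-C. Graf von Bothmer,
Birationally isotrivial fiber spaces, arXiv:1405.1389.

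\bibitem{CTO} J.-L. Colliot-Th\'el\`ene and M. Ojanguren, Vari\'et\'es
unirationnelles non rationnelles: au-del\`a de l'exemple d'Artin et Mumford,
\emph{Invent. Math.} 97 (1989), 141--158.

\bibitem{FHV} S. Frei, B. Hassett and A. V\'arilly-Alvarado, Reduction of
Brauer classes on K3 surfaces, rationality and derived equivalence,
arXiv:2111.08668.

\bibitem{FJ} S. Frei and L. Ji, A threefold violating a local-to-global
principle for rationality, arXiv:2304.09306.

\bibitem{HPT} B. Hassett, A. Pirutka and Y. Tschinkel, Stable rationality of
quadric surface bundles over surfaces, \emph{Acta Math.} 220 (2018), 341--365.

\bibitem{Lam} T.~Y. Lam, \emph{Introduction to Quadratic Forms over Fields},
Graduate Studies in Mathematics 67, Amer. Math. Soc., 2005.

\bibitem{MT} D. Maulik and S. Tayou, Vanishing of Brauer classes on K3
surfaces under reduction, arXiv:2303.16401.

\bibitem{SZ} A.~N. Skorobogatov and Yu.~G. Zarhin, The Brauer group and the
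Brauer--Manin set of products of varieties, \emph{J. Eur. Math. Soc.} 16
(2014), 749--768.

\bibitem{Tate} J. Tate, Endomorphisms of abelian varieties over finite fields,
\emph{Invent. Math.} 2 (1966), 134--144.

\end{thebibliography}

\end{document}
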